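# On finiteness properties of framed mapping class groups, twist curves and surface braids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the group of mapping classes preserving a framing of a compact oriented surface of genus $g$ with nonempty boundary is of type $F_k$ whenever $g\ge 4k+2$. In particular, it is finitely presented when $g\ge 10$.

We record a framing by the curves along which it twists relative to an ambient one, as in Pstrągowski's calculus of framed surfaces. Dragging handles around the surface changes these curves in a computable way. This leads to a finiteness theorem for surface braid groups, which we also prove.

It follows that, in large genus, the monodromy groups of non-hyperelliptic strata of abelian differentials and of plane curve singularities other than $A_n$ and $D_n$ are finitely presented.

## Introduction

A *framing* of a compact oriented surface $\Sigma$ with nonempty boundary is an oriented trivialisation $\phi$ of its tangent bundle. The mapping classes that preserve $\phi$, up to isotopy relative to the boundary, form the *framed mapping class group* $\mathrm{Mod}(\Sigma)[\phi]$. These groups and their variants occur as the monodromy groups of strata of abelian differentials [CS] and of plane curve singularities [PS]. In genus at least two they have infinite index in $\mathrm{Mod}(\Sigma)$, so they do not automatically inherit its finiteness properties. To our knowledge, the following question has remained open.

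**Finite presentation problem.** *Is the framed mapping class group of a surface of large genus finitely presented?*

Calderon and Salter [CS] found finite generating sets, in genus at least five, for the framings that come from abelian differentials. Randal-Williams [RW] proved homological stability for framed surfaces. This controls homology with constant coefficients in a range of degrees, but does not give finite presentability. For other subgroups of infinite index, the closest results are finite generation of the Johnson kernel [EH, CEP] and Ershov's finite presentability of some partial Torelli subgroups of automorphism groups of free groups [E]. These works use the geometric invariants of Bieri, Neumann, Strebel and Renz, as we will.

Pstrągowski [Ps] passes from a finite presentation of the oriented bordism bicategory to one of the framed bordism bicategory. He compares a framing with an *ambient* one and uses the Thom–Pontryagin construction to record the difference as a system of curves, the Serre submanifold. The framed problem then becomes the oriented problem together with moves on these curves. Similar curves appear in [Ku] as twist fronts. The bordism bicategory only remembers diffeomorphism classes of framed surfaces, whereas we study their automorphism groups. We borrow his curves to compute how mapping classes change a framing.

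The proof has an algebraic part and a geometric part. For the first, call a pure braid in a surface *balanced* if the homology classes of its strands add up to zero.

**Theorem A** (Finiteness for balanced braids, Theorem 2.2). *The group of balanced pure braids on $n$ strands in a compact oriented surface with nonempty boundary is of type $F_{n-1}$.*

This is an analogue, for configuration spaces, of the Stallings–Bieri groups and of the subgroups of products of surface groups studied in [DPS].

In the geometric part, a *handle* is a subsurface of genus one with one boundary component. If we collapse a handle to a point, the twist curves acquire two ends there, counted with sign. Dragging the point along a loop lays down two more copies of that loop. Any even change of framing on the remaining surface can therefore be undone by a braid, and the ambiguity in doing so is a balanced braid.

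**Theorem B** (Stabilisers of handles, Theorem 3.3). *In any framed mapping class group, the stabiliser of a system of $n\geq 1$ disjoint handles is of type $F_{n-1}$.*

An induction that cuts off handles would ordinarily run into surfaces of low genus, where the relevant complexes are not sufficiently connected. Theorem B allows it to stop after $k+1$ cuts. Together with a connectivity theorem of Putman for oriented surfaces, this gives our main result.

**Theorem C** (Finiteness of framed mapping class groups, Theorem 5.1). *Let $\phi$ be any framing of a compact oriented surface $\Sigma$ of genus $g$ with nonempty boundary. If $g\ge 4k+2$, then $\mathrm{Mod}(\Sigma)[\phi]$ is of type $F_k$. In particular, it is finitely presented if $g\ge 10$.*

The bound depends neither on the framing nor on the number of boundary components. We do not settle finite presentability for $g\le 9$.

**Theorem D** (Monodromy groups, Theorem 5.2). *In genus $g\ge 10$, the monodromy group of a non-hyperelliptic component of a stratum of abelian differentials is finitely presented. So is the geometric monodromy group of an isolated plane curve singularity not of type $A_n$ or $D_n$. In both cases the kernel of the monodromy homomorphism is the normal closure of finitely many elements.*

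### Description of specific chapters

Chapter 1 is introductory. It sets up twist curves and treats a single handle, and its contents are well known.

Chapter 2 proves the finiteness theorem for balanced braids.

Chapter 3 computes how dragging handles changes a framing, and deduces Theorem B.

Chapter 4 constructs a highly connected complex on which the framed mapping class group acts with finitely many orbits of simplices.

Chapter 5 proves Theorems C and D.

### Notation and terminology

Surfaces are compact, connected and oriented, with nonempty boundary. Mapping classes are represented by diffeomorphisms that are the identity near the boundary. Subsurfaces lie in the interior. Homology has integer coefficients. For standard facts on mapping class groups we refer to [FM].

A group is *of type $F_k$* if it has a classifying space with finite $k$-skeleton, and *of type $F_\infty$* if this holds for all $k$. Thus $F_1$ means finitely generated and $F_2$ means finitely presented. A space is $(-1)$-connected if it is nonempty, and every space is $d$-connected for $d\le -2$.

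### Finiteness issues

**Permanence.** Type $F_k$ passes to subgroups and overgroups of finite index. Let $1\to N\to G\to Q\to 1$ be exact. If $N$ and $Q$ are of type $F_k$, then so is $G$. If $G$ is of type $F_k$ and $N$ is of type $F_\infty$, then $Q$ is of type $F_k$. See [Ge, §7.2]. Mapping class groups of surfaces are of type $F_\infty$ [I].

**Criteria for finiteness.** We use two criteria. The first is from [Br]; see also [Ge, §7.3].

**Theorem** (Brown). *Suppose $G$ acts simplicially on a $(k-1)$-connected complex with finitely many orbits of simplices, and every simplex stabiliser is of type $F_k$. Then $G$ is of type $F_k$.*

The second is the homotopical form [Re] of the theorem of Bieri and Renz [BR]; see also [BG]. Its hypothesis says that each $\chi$ lies in the invariant $\Sigma^k(G)$.

**Theorem** (Bieri–Renz). *Let $Y$ be a finite aspherical complex with universal cover $\widetilde Y$, let $G=\pi_1Y$, and let $N\le G$ contain $[G,G]$. Suppose that for each nonzero homomorphism $\chi\colon G\to\mathbb R$ vanishing on $N$ there are a continuous function $h\colon\widetilde Y\to\mathbb R$ and a constant $\lambda$ such that*

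* *$h(\beta y)=h(y)+\chi(\beta)$ for all $\beta\in G$ and $y\in\widetilde Y$;*
* *for $0\le j\le k-1$, every map from a $j$-sphere to $\{h\ge0\}$ is null-homotopic in $\{h\ge-\lambda\}$.*

*Then $N$ is of type $F_k$.*

**Complexes of subsurfaces.** Let $\mathcal S_2(\Sigma)$ be the simplicial complex whose vertices are isotopy classes of subsurfaces of genus two with one boundary component. A set of vertices spans a simplex if it has disjoint representatives.

**Theorem** (Putman [Pu]). *If $\Sigma$ has genus $g$, then $\mathcal S_2(\Sigma)$ is $\lfloor (g-5)/3\rfloor$-connected.*

This is the case $h=2$ of Putman's bound $(g-2h-1)/(h+1)$ for subsurfaces of genus $h$. It is vacuous for $g\le1$. Putman works with parametrised subsurfaces, and choosing a parametrisation of each vertex exhibits our complex as a retract of his.

## 1. Framed surfaces of genus one

In this chapter we describe framings by curves and work out the case of a single handle. The material is a reformulation of the theory of winding numbers, for which see [HJ, T].

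### 1.1. Twist curves

Two framings $\phi,\phi'$ of $\Sigma$ differ by a map $\phi'/\phi\colon\Sigma\to GL_2^+(\mathbb R)$. We retract this group onto $SO(2)$ and regard $\phi'/\phi$ as a map to the circle. The preimage of a regular value is an oriented $1$-manifold, which we call a **twist curve**.

Suppose the framings agree near $\partial\Sigma$, and take the regular value to be different from the identity. The twist curve is then closed, and we write $\phi'-\phi\in H_1(\Sigma)$ for its class. It is Poincaré dual to the class of $\phi'/\phi$ in $H^1(\Sigma,\partial\Sigma)$.

Fix $\phi$. Let $\mathrm{Fr}(\Sigma)$ be the set of framings that agree with $\phi$ near the boundary, up to isotopy relative to the boundary. Since the circle is a $K(\mathbb Z,1)$, each element of $\mathrm{Fr}(\Sigma)$ is $\phi+x$ for a unique $x\in H_1(\Sigma)$.

**Definition 1.1.** The **twist class** of $f\in\mathrm{Mod}(\Sigma)$ is $\tau(f)=f_*\phi-\phi\in H_1(\Sigma)$.

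Thus $\mathrm{Mod}(\Sigma)[\phi]=\tau^{-1}(0)$, and

$$f_*(\phi+x)=\phi+\tau(f)+f_*x,\qquad \tau(ff')=\tau(f)+f_*\tau(f').\tag{1}$$

The function $\tau$ is unchanged by any isotopy of $\phi$, even one that moves it on the boundary, because $f_*\phi/\phi$ remains the identity there throughout. If $f$ is supported in a subsurface, then so is its twist curve, and $\tau(f)$ is the image of the twist class computed in that subsurface.

There are two common variants of the framed mapping class group. The **free** variant is the stabiliser of $\phi$ up to arbitrary isotopy. For the **punctured** variant, cap each boundary component with a punctured disc and take the stabiliser of the isotopy class of $\phi$ in the mapping class group of the punctured surface.

**Proposition 1.2.** *If $\mathrm{Mod}(\Sigma)[\phi]$ is of type $F_k$, then so are both variants.*

*Proof.* Let $B\subseteq H_1(\Sigma)$ be spanned by the boundary components. It is dual to the kernel of $H^1(\Sigma,\partial\Sigma)\to H^1(\Sigma)$, so the free variant is $\tau^{-1}(B)$. Mapping classes fix $B$ pointwise. Hence $\tau$ restricts to a homomorphism $\tau^{-1}(B)\to B$ with kernel $\mathrm{Mod}(\Sigma)[\phi]$ and finitely generated abelian image. This proves the claim for the free variant.

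The quotient of the free variant by the abelian group generated by the boundary twists has finite index in the punctured variant. $\square$

### 1.2. Framings of a handle

Let $T$ be a handle. Identify it with a flat torus minus a disc, and use the constant framing as the ambient one. Every nonseparating simple closed curve in $T$ is isotopic to a straight one, so its winding number for this framing is zero. This property determines the framing up to free isotopy. In particular, its free isotopy class does not depend on the identification.

Comparison with the flat framing assigns to every framing $\phi$ of $T$ a class

$$w(\phi)\in H^1(T)\cong\mathbb Z^2,$$

which is natural under orientation-preserving diffeomorphisms. As $T$ has one boundary component, Poincaré duality gives an isomorphism $H_1(T)\cong H^1(T)$, written $x\mapsto x^\vee$. We have $w(\phi+x)=w(\phi)+x^\vee$.

**Definition 1.3.** A framed handle is **reduced** if $w(\phi)$ is zero or primitive.

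**Proposition 1.4.** *The reduced framings form two $\mathrm{Mod}(T)$-orbits in $\mathrm{Fr}(T)$. For every framing $\phi$, the group $\mathrm{Mod}(T)[\phi]$ is of type $F_\infty$.*

*Proof.* The map $w\colon\mathrm{Fr}(T)\to\mathbb Z^2$ is an equivariant bijection. The group $\mathrm{Mod}(T)$ acts on $\mathbb Z^2$ through a surjection onto $SL_2(\mathbb Z)$ with kernel $\mathbb Z$. This action is transitive on primitive vectors, and the stabiliser of any vector in $SL_2(\mathbb Z)$ is either infinite cyclic or the whole group. $\square$

## 2. Balanced braids

This chapter contains the algebraic part of the argument, and involves no framings.

### 2.1. Heights on configuration spaces

Let $S$ be a surface and let $C\subseteq S^n$ be the space of ordered configurations of $n\geq1$ distinct points, which may lie on the boundary. By the Fadell–Neuwirth fibrations, $C$ is aspherical. Its fundamental group is the pure braid group $P_n(S)$.

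**Definition 2.1.** For a pure braid $\beta$ with strands $\gamma_1,\dots,\gamma_n$, put

$$a(\beta)=[\gamma_1]+\dots+[\gamma_n]\in H_1(S).$$

The group of **balanced braids** is $N_n(S)=\ker a$.

The homomorphism $a$ is surjective, since one point can travel around any homology class while the others stay fixed.

**Theorem 2.2** (Finiteness for balanced braids). *The group $N_n(S)$ is of type $F_{n-1}$.*

We first choose a finite model for $C$. Triangulate $S^n$ so that the tuples with a repeated entry form a full subcomplex. Let $Y$ be the subcomplex spanned by the remaining vertices. Linear interpolation gives a deformation retraction of $C$ onto $Y$, during which each point stays inside one closed simplex. Lift the retraction to the universal covers, obtaining $\rho\colon\widetilde C\to\widetilde Y$.

A nonzero character $\chi\colon P_n(S)\to\mathbb R$ vanishing on $N_n(S)$ has the form $\xi\circ a$ for a nonzero $\xi\colon H_1(S)\to\mathbb R$. Fix such a character. On the universal cover of $S$, choose a continuous function $\eta\colon\widetilde S\to\mathbb R$ with $\eta(\gamma z)=\eta(z)+\xi([\gamma])$ for every deck transformation $\gamma$.

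Define the **height** $h\colon\widetilde C\to\mathbb R$ by pulling back $\eta(z_1)+\dots+\eta(z_n)$ along a lift $\widetilde C\to\widetilde S^{\,n}$ of the inclusion. Then $h(\beta x)=h(x)+\chi(\beta)$.

**Lemma 2.3.** *There is a constant $\lambda_1$ such that $|h(\rho(x))-h(x)|\le\lambda_1$ for all $x\in\widetilde C$.*

*Proof.* The oscillation of $\sum_i\eta(z_i)$ on a closed simplex of $\widetilde S^{\,n}$ is finite and invariant under deck transformations. There are finitely many orbits of simplices, and the images of $x$ and $\rho(x)$ lie in a common simplex. $\square$

**Lemma 2.4.** *There are a finite union $Z\subset S$ of disjoint properly embedded arcs, a continuous function $m\colon C\to[0,\infty)$, a flow $\Phi_t$ on $\widetilde C$ and a constant $\lambda_2$ with the following properties.*

1. *The function $m$ is positive on every configuration that has a point outside $Z\cup\partial S$.*
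2. *Writing $m$ also for its pullback to $\widetilde C$, we have, for all $t\ge0$,*
$$h(\Phi_tx)\ \ge\ h(x)+t\,m(x)-\lambda_2.$$

*Proof.* Present $S$ as a disc with bands attached. The cores of the bands, closed up in the disc, form a basis of $H_1(S)$. One of them, say $c$, can therefore be oriented so that $\kappa=\xi([c])>0$. Let $Z$ consist of the cocores of all the other bands.

Cutting along $Z$ gives an annulus $A=\mathbb R/\mathbb Z\times[0,1]$ with core $c$. Use coordinates $(\theta,r)$, with $\theta$ increasing along $c$. The regluing map $q\colon A\to S$ is injective on the interior and takes $\partial A$ onto $Z\cup\partial S$. The flow

$$(\theta,r)\longmapsto\bigl(\theta+t\,r(1-r),\ r\bigr)$$

fixes $\partial A$, so it descends to a flow of homeomorphisms of $S$. Let it act on all the points of a configuration, and let $\Phi_t$ be its lift to $\widetilde C$. The function $r(1-r)$ also descends to $S$. We put $m=\kappa\sum_i r_i(1-r_i)$, which satisfies (1).

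For any lift $\widetilde q\colon\mathbb R\times[0,1]\to\widetilde S$ of $q$, the function $\eta(\widetilde q(\theta,r))-\kappa\theta$ is continuous and periodic in $\theta$. Its oscillation is thus a finite number $\nu$. This number does not depend on the lift, because deck transformations shift $\eta$ by constants. In time $t$, the value of $\eta$ at the $i$-th point increases by at least $\kappa t\,r_i(1-r_i)-\nu$. Summing over $i$ gives (2) with $\lambda_2=n\nu$. $\square$

### 2.2. Proof of the finiteness theorem for braids

The flow pushes a configuration upwards unless all of its points are fixed. This exception has codimension $n$, which is the source of the bound in the theorem.

*Proof of Theorem 2.2.* We verify the hypothesis of the Bieri–Renz theorem for $Y$ and $k=n-1$. Let $\chi$ and $h$ be as above, and let $s$ be a map from a $j$-sphere to $\widetilde Y\cap\{h\ge0\}$, where $j\le n-2$. Since $\widetilde C$ is contractible, $s$ extends to a map $F\colon D^{j+1}\to\widetilde C$.

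Using a collar of $\partial S$, perturb $F$ so that all its configurations lie in the interior of $S$. In the configuration space of the interior, the configurations contained in $Z$ form a closed submanifold of codimension $n$. As $j+1<n$, a second perturbation makes $F$ miss this submanifold. Choose both perturbations so small that together they change heights by less than $1$ at all times. Call the resulting map $F'$.

By Lemma 2.4(1), $m$ is positive on the image of $F'$. By compactness it has a positive lower bound there. Lemma 2.4(2) now shows that $\Phi_t\circ F'$ lies in $\{h\ge0\}$ for large $t$. The same inequality shows that the boundary sphere stays in $\{h\ge-1-\lambda_2\}$ during the flow.

Consequently, $s$ is null-homotopic in $\widetilde C\cap\{h\ge-1-\lambda_2\}$. Apply $\rho$, which fixes $s$. By Lemma 2.3 we obtain a null-homotopy in

$$\widetilde Y\cap\{h\ge-1-\lambda_1-\lambda_2\}.$$

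This constant is independent of $s$, as required. $\square$

## 3. Calculus of handles

We now return to a framed surface $(\Sigma,\phi)$ of genus $g$, and write $\Gamma=\mathrm{Mod}(\Sigma)[\phi]$. Our goal is to express the stabiliser of a system of handles in terms of an oriented mapping class group and a group of balanced braids.

### 3.1. Dragging handles

Let $\sigma=\{T_1,\dots,T_n\}$ be a system of $n\ge1$ disjoint handles. Let $\Sigma_\sigma$ be the surface left after removing their interiors, and let $S$ be obtained from it by gluing in a disc $D_i$ in place of each $T_i$. Both surfaces are connected of genus $g-n$, and $\partial S=\partial\Sigma$. Mayer–Vietoris gives

$$H_1(\Sigma)=H_1(S)\oplus H_1(T_1)\oplus\dots\oplus H_1(T_n).\tag{2}$$

Here $H_1(S)$ is identified with the image of $H_1(\Sigma_\sigma)$. Both are the quotient of $H_1(\Sigma_\sigma)$ by the classes $[\partial T_i]$.

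Since $S$ has nonempty boundary, we have the Birman exact sequences

$$1\to P_\sigma\to\mathrm{Mod}(\Sigma_\sigma)\to\mathrm{Mod}(S)\to1,\qquad 1\to\mathbb Z^n\to P_\sigma\to P_n(S)\to1.$$

The group $P_\sigma$ consists of the mapping classes obtained by dragging the discs around $S$. We write $a\colon P_\sigma\to H_1(S)$ for the induced surjection. Mapping classes of $\Sigma_\sigma$ and of the $T_i$ act on $\Sigma$ by extension by the identity.

The next formula is a form of the known effect of point pushing on winding numbers; compare [HJ, CS]. We derive it from twist curves.

**Proposition 3.1** (Dragging formula). *Every $f\in P_\sigma$ acts trivially on $H_1(\Sigma)$, and its twist class is*

$$\tau(f)=\pm2\,a(f)\in H_1(S),$$

*with a sign independent of $f$.*

**Corollary 3.2.** *Every framed surface of genus two with one boundary component contains a reduced handle.*

*Proof of Proposition 3.1.* Regard $f$ as a diffeomorphism of $S$ that is the identity near the discs and near $\partial S$. Choose an isotopy $f_t$ from the identity to $f$, relative to $\partial S$. Let $\gamma_i$ be the loop traced by the centre of $D_i$, so that $a(f)=\sum_i[\gamma_i]$. The map $f$ acts trivially on every summand of (2), which proves the first claim.

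Choose an ambient framing $\psi$ of all of $S$. On $\Sigma_\sigma$ consider $u=\phi/\psi$, which we may assume takes values in $SO(2)$ after an isotopy of $\phi$. Let $K$ be a twist curve of $u$, transverse to the boundary.

By the Poincaré–Hopf theorem, the winding number of $\partial T_i=\partial D_i$ is $\chi(T_i)=-1$ for $\phi$ and $\chi(D_i)=1$ for $\psi$. Here $\chi$ denotes the Euler characteristic. Hence $u$ has degree $\pm2$ on $\partial D_i$, with the same sign for every $i$. The ends of $K$ on $\partial D_i$ therefore have algebraic count $\pm2$.

The comparison $f_*\phi/\phi$ is the product of the three comparisons

$$f_*\phi/f_*\psi=u\circ f^{-1},\qquad f_*\psi/\psi,\qquad \psi/\phi=u^{-1}.$$

The middle factor is the identity near $\partial\Sigma_\sigma$. Its twist curve represents $f_*\psi-\psi$ in $H_1(S)$, which vanishes because of the isotopy $f_t$.

The product of the two outer factors is also the identity near $\partial\Sigma_\sigma$. It is dual to the cycle $f(K)-K$, as one sees by comparing its degree along any loop or properly embedded arc with the intersection number. Thus

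$$\tau(f)=[f(K)-K]\in H_1(S).$$

During the isotopy, $K$ sweeps out a $2$-chain in $S$. Its boundary consists of $f(K)-K$ and the tracks of the ends of $K$. The ends on $\partial S$ do not move. Each end on $\partial D_i$ traces a loop freely homotopic to $\gamma_i$. Counting these ends with sign gives $[f(K)-K]=\pm2\sum_i[\gamma_i]$. $\square$

*Proof of Corollary 3.2.* Choose disjoint handles $T$ and $T'$, and apply the proposition to $\sigma=\{T'\}$. The summand $H_1(S)$ is then $H_1(T)$, so $\tau(f)$ can be any element of $2H_1(T)$. Choose $f$ so that

$$w\bigl((f_*\phi)|_T\bigr)=w(\phi|_T)+\tau(f)^\vee$$

has both coordinates in $\{0,1\}$. Then $T$ is reduced for $f_*\phi$, and so $f^{-1}(T)$ is reduced for $\phi$. $\square$

### 3.2. Stabilisers of handles

Let $\Gamma_\sigma\le\Gamma$ be the stabiliser of the set of isotopy classes of the handles in $\sigma$.

**Theorem 3.3** (Stabilisers of handles). *If $\sigma$ consists of $n\ge1$ handles, then $\Gamma_\sigma$ is of type $F_{n-1}$.*

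*Proof.* Consider the gluing homomorphism

$$\mathrm{Mod}(\Sigma_\sigma)\times\prod_i\mathrm{Mod}(T_i)\longrightarrow\mathrm{Mod}(\Sigma).$$

Its image consists of the mapping classes preserving each $T_i$ up to isotopy. Its kernel is the finitely generated abelian group generated by the differences of the Dehn twists on the two sides of each $\partial T_i$; see [FM, §3.6].

The twist curve of a glued diffeomorphism is the union of the twist curves of its pieces. Their classes lie in distinct summands of (2). The preimage of $\Gamma$ is therefore

$$G\times\prod_i\mathrm{Mod}(T_i)[\phi],\qquad\text{where}\quad G=\{f\in\mathrm{Mod}(\Sigma_\sigma):\tau(f)=0\text{ in }H_1(S)\}.$$

The image of this product has finite index in $\Gamma_\sigma$. By Proposition 1.4 and permanence, it suffices to prove that $G$ is of type $F_{n-1}$.

Since $H_1(S)$ is torsion-free, Proposition 3.1 gives $G\cap P_\sigma=\ker a$. This is an extension of $N_n(S)$ by $\mathbb Z^n$, so it is of type $F_{n-1}$ by Theorem 2.2.

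It remains to study the image of $G$ in $\mathrm{Mod}(S)$. Let $G'\le\mathrm{Mod}(\Sigma_\sigma)$ consist of the elements with $\tau(f)\in2H_1(S)$. It is the stabiliser of zero for the action $x\mapsto\tau(f)+f_*x$ on the finite set $H_1(S)/2H_1(S)$. Thus it has finite index.

Given $f\in G'$, Proposition 3.1 provides $p\in P_\sigma$ with $\tau(p)=-\tau(f)$. As $p$ acts trivially on homology, (1) gives $\tau(pf)=0$. Hence $G$ and $G'$ have the same image in $\mathrm{Mod}(S)$. This image has finite index, so it is of type $F_\infty$. It follows that $G$ is of type $F_{n-1}$. $\square$

## 4. The complex of reduced handles

To apply Brown's criterion we need a complex with finitely many orbits. The complex of all handles is too large for this, since the divisibility of $w$ is an invariant of a handle. We therefore use only reduced ones.

**Definition 4.1.** The **complex of reduced handles** $X(\Sigma,\phi)$ has as vertices the isotopy classes of handles on which $\phi$ is reduced. A set of vertices spans a simplex if it has disjoint representatives.

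Its dimension is at most $g-1$. The usual correspondence between curves disjoint from a multicurve and curves in the cut surface identifies the link of a simplex $\sigma$ with $X(\Sigma_\sigma,\phi)$.

### 4.1. Orbits of simplices

**Proposition 4.2.** *The group $\Gamma$ has finitely many orbits of simplices in $X(\Sigma,\phi)$.*

*Proof.* Fix $1\le n\le g$ and a system $\sigma=\{T_1,\dots,T_n\}$ of disjoint handles. Let $M\le\mathrm{Mod}(\Sigma)$ be its stabiliser. Let $R\subseteq\mathrm{Fr}(\Sigma)$ be the set of framings for which all the $T_i$ are reduced.

Let $\sigma'$ be a simplex with $n$ vertices. By the classification of surfaces, there is $f\in\mathrm{Mod}(\Sigma)$ with $f(\sigma')=\sigma$, and then $f_*\phi\in R$. Suppose a second simplex $\sigma''$ and mapping class $f'$ give a framing in the same $M$-orbit, say $e_*f_*\phi=f'_*\phi$ with $e\in M$. Then $(f')^{-1}ef$ lies in $\Gamma$ and carries $\sigma'$ to $\sigma''$. So it is enough to show that $R/M$ is finite.

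Using (2), write a framing as $\phi+y+x_1+\dots+x_n$. Its class $w$ on $T_i$ is $w(\phi|_{T_i})+x_i^\vee$. By (1), the group $\mathrm{Mod}(T_i)$ changes only $x_i$. By Proposition 1.4, it has two orbits on the values of $x_i$ that make $T_i$ reduced.

By (1) and Proposition 3.1, the group $P_\sigma$ fixes every $x_i$ and translates $y$ by arbitrary elements of $2H_1(S)$. Therefore $R/M$ has at most $2^n\,|H_1(S)/2H_1(S)|$ elements. $\square$

### 4.2. Connectivity

We deduce connectivity of the framed complex from that of an oriented one. The method, which is to enlarge the complex and then retract, is Putman's [Pu]. The comparison of the two complexes is a standard link argument, as in [HV].

**Proposition 4.3.** *If $\Sigma$ has genus $g$, then $X(\Sigma,\phi)$ is $\lfloor(g-5)/3\rfloor$-connected.*

*Proof.* Put $d=\lfloor(g-5)/3\rfloor$ and $X=X(\Sigma,\phi)$. We may assume $d\ge-1$. Let $W$ be the complex whose vertices are those of $X$ together with those of $\mathcal S_2(\Sigma)$. Its simplices are again the sets with disjoint representatives.

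By Corollary 3.2, we can choose a reduced handle inside each vertex of $\mathcal S_2(\Sigma)$. Handles chosen inside disjoint subsurfaces are disjoint, so these choices define a simplicial retraction $W\to X$. It therefore suffices to show that $W$ is $d$-connected.

Let $W_p\subseteq W$ consist of the simplices with at most $p+1$ vertices in $X$. Then $W_{-1}=\mathcal S_2(\Sigma)$, which is $d$-connected by Putman's theorem. We obtain $W_p$ from $W_{p-1}$ by attaching, for each $p$-simplex $\sigma$ of $X$, the contractible join

$$\sigma*\mathcal S_2(\Sigma_\sigma)\qquad\text{along}\qquad\partial\sigma*\mathcal S_2(\Sigma_\sigma).$$

The surface $\Sigma_\sigma$ has genus $g-p-1$, and

$$\left\lfloor\frac{g-p-6}{3}\right\rfloor\ \ge\ d-p-1.$$

By Putman's theorem, $\mathcal S_2(\Sigma_\sigma)$ is thus $(d-p-1)$-connected. Its join with the $(p-1)$-sphere $\partial\sigma$ is $(d-1)$-connected.

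Attaching contractible complexes along $(d-1)$-connected subcomplexes preserves $d$-connectedness. By induction every $W_p$ is $d$-connected, and $W=W_{g-1}$. $\square$

## 5. Finiteness of framed mapping class groups

In this chapter we combine the preceding results and apply them to monodromy groups.

### 5.1. Proof of the finiteness theorem

**Theorem 5.1** (Finiteness of framed mapping class groups). *Let $k\ge1$, and let $(\Sigma,\phi)$ be a framed surface of genus $g\ge4k+2$. Then $\mathrm{Mod}(\Sigma)[\phi]$ and its free and punctured variants are of type $F_k$.*

*Proof.* Write $X=X(\Sigma,\phi)$. We show that $\Gamma_\sigma$ is of type $F_k$ for every simplex $\sigma$ of $X$. We include the empty simplex, whose stabiliser is $\Gamma$ and whose link is $X$. The proof is by downward induction on the number $n$ of vertices of $\sigma$.

If $n\ge k+1$, the claim follows from Theorem 3.3.

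Suppose $n\le k$. The group $\Gamma_\sigma$ acts on the link $X(\Sigma_\sigma,\phi)$, and we check the three hypotheses of Brown's criterion.

First, $\Sigma_\sigma$ has genus $g-n\ge3k+2$. By Proposition 4.3, the link is $(k-1)$-connected.

Second, Proposition 4.2 implies that $\Gamma$ has finitely many orbits of pairs consisting of a simplex and one of its faces. Hence $\Gamma_\sigma$ has finitely many orbits of simplices in the link.

Third, let $\sigma'$ be a nonempty simplex of the link. Its stabiliser is $\Gamma_\sigma\cap\Gamma_{\sigma'}$, which has finite index in $\Gamma_{\sigma\cup\sigma'}$. The latter group is of type $F_k$ by the inductive hypothesis.

Brown's criterion now shows that $\Gamma_\sigma$ is of type $F_k$. Taking $\sigma$ to be empty gives the result for $\Gamma$, and Proposition 1.2 gives it for the two variants. $\square$

### 5.2. Monodromy groups

We recall two identifications of monodromy groups, both valid in genus at least five.

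Let $\mathcal H$ be a non-hyperelliptic component of a stratum of abelian differentials. Its orbifold fundamental group maps to the mapping class group of the underlying surface, punctured at the zeros. Calderon and Salter [CS] proved that the image is the stabiliser of the framing given by the horizontal vector field. In our terminology, this is a punctured variant.

Now consider an isolated plane curve singularity that is not of type $A_n$ or $D_n$. The fundamental group of the complement of the discriminant in a versal deformation maps to the mapping class group of the Milnor fibre. Portilla Cuadrado and Salter [PS] proved that the image is the framed mapping class group of the framing given by the Hamiltonian vector field.

**Theorem 5.2** (Monodromy groups). *In either situation, let $g$ be the genus of the surface, and let $k\geq1$. If $g\ge4k+2$, the monodromy group is of type $F_k$. If $g\ge10$, the kernel of the monodromy homomorphism is the normal closure of finitely many elements.*

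*Proof.* The first statement follows from Theorem 5.1 and the identifications just recalled.

For the second, both fundamental groups are finitely generated. A stratum is the quotient of a smooth quasi-projective variety by a finite group, and the fundamental group of the discriminant complement is generated by finitely many meridians. A surjection from a finitely generated group onto a finitely presented group has finitely normally generated kernel. $\square$

### 5.3. Future directions

**The range of genera.** The bound $4k+2$ is the sum of two terms: $k$ comes from the handles removed during the induction, and $3k+2$ from Proposition 4.3. We do not know the optimal bound, nor whether these groups are of type $F_\infty$. The proof of Proposition 4.3 makes no use of the handles that have already been removed. Dragging them may give better connectivity.

**Explicit relations.** Theorem 5.1 shows that finitely many relations suffice among the Dehn twist generators of [CS] in genus at least ten, but it does not list them. An explicit list would give normal generators for the kernels in Theorem 5.2. A natural first step is to extract a presentation of $N_3(S)$ from the flow in Lemma 2.4.
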